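\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bR{\mathbb{R}}
\newcommand\SI{\mathbb{S}}
\newcommand\cC{\mathcal{C}}

\begin{document}

\title[Reflection orbifolds with radial ends]
{A dimension bound for properly convex real projective reflection orbifolds: the closed case and the case of radial ends}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Reflection groups are a principal source of properly convex real projective orbifolds and of examples of their ends.
Vinberg, Prokhorov and Khovanskii proved that hyperbolic reflection groups of finite covolume do not exist in high dimensions.
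We prove the corresponding theorem in real projective geometry, without assuming strict convexity.
Above an absolute dimension, a projective Coxeter polytope whose edges have finite stabilizers generates a virtually abelian group.
This covers closed reflection orbifolds, those of finite volume, and those with a radial end at each missing vertex.
In particular, in high dimensions a Coxeter group dividing a properly convex domain is virtually abelian.
The proof combines a count of faces, which discounts the simplices produced by cycles in the Coxeter diagram, with a rank estimate that replaces the Lorentzian form.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Preliminary definitions.}
We follow Vinberg \cite{Vin71} and Marquis \cite{Mar}. The survey \cite{LM} gives more background.

\subsubsection{Coxeter polytopes and their groups.}
Let $V=\bR^{n+1}$, and let $\SI^n$ be the sphere of rays in $V$.
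A \emph{polytope} $P\subset\SI^n$ is the image of a cone
\[\{x\in V \mid \alpha_s(x)\le 0 \hbox{ for all } s\in S\}\]
which has nonempty interior and contains no line. Here $S$ is finite and no inequality is redundant, so $S$ is the set of facets.
We call $P$ a \emph{Coxeter polytope} when it is given with vectors $v_s$, $s\in S$, whose \emph{Cartan matrix} $A_{st}=\alpha_s(v_t)$ satisfies $A_{ss}=2$ and, for $s\ne t$,
\begin{itemize}
\item $A_{st}\le 0$, and $A_{st}=0$ if and only if $A_{ts}=0$;
\item $A_{st}A_{ts}=4\cos^2(\pi/m_{st})$ for an integer $m_{st}\ge2$, or else $A_{st}A_{ts}\ge4$, in which case $m_{st}=\infty$.
\end{itemize}
By \cite{Vin71}, the reflections $x\mapsto x-\alpha_s(x)v_s$ generate a discrete group $W$, which is the Coxeter group with exponents $m_{st}$. The translates of $P$ tile a convex set, whose interior $\Omega$ is the \emph{Vinberg domain}. The stabilizer of $x\in P$ is generated by the reflections in the facets of
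\[S_x=\{s\in S\mid \alpha_s(x)=0\}.\]
If $W$ is irreducible and is neither finite nor affine, then $\Omega$ is properly convex.

\subsubsection{Reflection orbifolds and their ends.}
The orbifold $\Omega/W$ is obtained from $P$ by deleting the points with infinite stabilizer. The polytope is
\begin{description}
\item[perfect] if no point is deleted, so that $\Omega/W$ is closed;
\item[2-perfect] if only vertices are deleted, that is, if every edge has finite stabilizer.
\end{description}
The facets through a vertex $v$ define a Coxeter polytope in the sphere of directions at $v$, the \emph{link} of $v$. If $P$ is 2-perfect, then its links are perfect. A deleted vertex then gives a \emph{radial end} in the sense of Choi \cite{Choi}. The segments ending at the vertex foliate an end neighborhood, and the transverse closed orbifold is the link.

\subsection{Main results.}
Choi \cite{Choi} studies the radial ends of properly convex orbifolds of any dimension whose holonomy is strongly irreducible. The most explicit examples of such orbifolds come from 2-perfect polytopes, and the known ones have small dimension. We show that this is forced.

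\begin{theorem}\label{thm-main}
Let $P\subset\SI^n$ be a Coxeter polytope with group $W$. Assume that
\begin{itemize}
\item $P$ is 2-perfect, and
\item $n>10^{76}$.
\end{itemize}
Then every irreducible factor of $W$ is finite or affine. In particular, $W$ is virtually abelian.
\end{theorem}

Finite and affine groups do occur in every dimension; see Example \ref{ex-cycle}. The constant is certainly far from optimal, and we have not tried to lower it.

Vinberg \cite{Vin84} proved that compact hyperbolic Coxeter polytopes have dimension at most $29$, using Nikulin's bound \cite{Nik} on the average complexity of faces. Prokhorov \cite{Pro} and Khovanskii \cite{Kho} obtained the bound $995$ for finite volume. Januszkiewicz and \'Swi\c{a}tkowski \cite{JS} adapted Vinberg's argument to Gromov hyperbolic Coxeter groups that are virtual Poincar\'e duality groups. Together with Benoist's theorem \cite{Ben1}, this bounds the dimension of a perfect polytope when $\Omega$ is strictly convex. However, the examples of Benoist \cite{Ben4} and of Choi, Lee and Marquis \cite{CLM} show that $\Omega$ need not be strictly convex. As far as we know, no bound was available in general, even for perfect polytopes.

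We keep Vinberg's overall scheme, which is to find a face with few facets and then show that it cannot exist. Both halves need new arguments. First, a cycle of any length in the Coxeter diagram may bound a simplicial face with finite vertex groups. Such faces could by themselves account for Nikulin's inequality, so the count must leave them out. Second, the Cartan matrix need not be symmetrizable, so there is no Lorentzian form whose signature restricts the diagram.

\begin{corollary}\label{cor-main}
Let $n>10^{76}$.
\begin{itemize}
\item[(i)] Let $\Gamma\subset\mathsf{SL}_\pm(n+1,\bR)$ be a discrete group acting cocompactly on a properly convex open subset of $\SI^n$. If $\Gamma$ is generated by reflections, or is isomorphic to a Coxeter group, then $\Gamma$ is virtually abelian.
\item[(ii)] Let $P\subset \SI^n$ be a Coxeter polytope whose group is irreducible and is neither finite nor affine. Then $\Omega/W$ has infinite Hilbert volume.
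\end{itemize}
\end{corollary}

The restriction is specific to reflection groups. Irreducible non-symmetric divisible domains exist in every dimension $n\ge2$, and for $n\ge 3$ they can be taken not strictly convex \cite{BV}.

\subsection{Outline.}
In Section \ref{sec-prelim}, we collect the facts about diagrams and Cartan matrices that we use.

In Section \ref{sec-setting}, we fix a hypothetical counterexample and introduce its cyclic faces. We find a face of large dimension that has only linearly many non-cyclic facets. It is obtained from an edge by releasing nodes that are far apart in the diagram of the edge. We then pass to a smaller set of nodes, which lie either in distinct components of that diagram or all on one path.

In Section \ref{sec-scattered}, we associate a matrix of rank at most two to an edge and exclude the first possibility.

In Section \ref{sec-collinear}, we exclude the second possibility by a walk along edges that avoids the cyclic faces. This proves Theorem \ref{thm-main}.

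In Section \ref{sec-cor}, we prove Corollary \ref{cor-main}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Coxeter diagrams}
We regard $S$ as a Coxeter diagram. Nodes $s,t$ are \emph{joined}, with label $m_{st}$, if $m_{st}\ge 3$. Subsets carry the induced diagram. We write $X+s$ and $X-s$ for adding and removing a node.

A diagram is \emph{spherical} if its group is finite. It is \emph{subaffine} if each of its components is spherical or affine. A \emph{cycle} means a diagram $\tilde A_m$ with $m\ge2$. The following facts are read off from the classification \cite[Chapter 2]{Hum}.
\begin{itemize}
\item[(D1)] A spherical diagram is a forest with degrees at most three. No node of degree three has two branches with three or more nodes each. A ball of radius $30$ has at most $91$ nodes.
\item[(D2)] In a subaffine diagram, a connected subset is joined to at most four nodes outside it, and a connected affine subset is a component.
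\item[(D3)] The connected subaffine diagrams with at least ten nodes are the cycles and the paths with labels $3$ in which each end is left plain, or is given the label $4$, or is forked. Such a path is spherical exactly when at least one end is plain.
\end{itemize}

Let $X$ be a diagram. Two nodes outside $X$ are \emph{linked through $X$} if they are joined to each other or are both joined to one component of $X$.

\begin{lemma}\label{lem-link}
Let $X\subset\Theta$ with $\Theta$ subaffine. Then a node of $\Theta\setminus X$ is linked through $X$ to at most $12$ other nodes of $\Theta\setminus X$.
\end{lemma}
\begin{proof}
By (D2), the node has at most four neighbors. Each neighbor either lies outside $X$, or lies in a component of $X$ that is joined to at most three other nodes.
\end{proof}

\subsection{Cartan matrices and faces}
Let $A_X$ be the principal submatrix of $A$ indexed by $X\subset S$. Inequalities between vectors are understood coordinatewise. By Vinberg \cite{Vin71} (see also \cite{Mar}), a connected $X$ is of exactly one of the following types.
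\begin{itemize}
\item \emph{Positive type}: $A_X$ is invertible and $A_X^{-1}$ has positive entries. This holds exactly when $X$ is spherical.
\item \emph{Zero type}: $A_Xc=0$ for some $c>0$. Then $X$ is affine.
\item \emph{Negative type}: $A_Xc<0$ for some $c>0$.
\end{itemize}
An affine diagram of negative type is $\tilde A_m$ for some $m\ge1$. In the last two cases we call $\sum_{s\in X}c_sv_s$ a \emph{Perron vector} of $X$. Every $\alpha_r$ is nonpositive on it. For $r\notin X$, the value is negative exactly when $r$ is joined to $X$.

Let $F_X$ be the set of points of $P$ lying on all the facets in $X$. The \emph{diagram of a face} is the set of facets containing it.

\begin{lemma}\label{lem-face}
Let $X\subset S$ be spherical. Then the forms $\alpha_s$, $s\in X$, are independent, and there is $x\in V$ with $\alpha_s(x)=0$ for $s\in X$ and $\alpha_s(x)<0$ for $s\notin X$. In particular, if $|X|\le n$, then $F_X$ is a face of dimension $n-|X|$ with diagram $X$.
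\end{lemma}
\begin{proof}
The forms are independent because $A_X$ is invertible. Let $x_0$ be an interior point of the cone. The vector $c=-A_X^{-1}(\alpha_s(x_0))_{s\in X}$ is nonnegative, and $x=x_0+\sum_{t\in X}c_tv_t$ has the required properties.
\end{proof}

So in a 2-perfect polytope, the faces of positive dimension are exactly the $F_X$ with $X$ spherical and $|X|\le n-1$. The diagram $T_e$ of an edge $e$ has $n-1$ nodes, and the faces containing $e$ are the $F_{T_e\setminus I}$ for $I\subset T_e$. In particular, all links are simple polytopes.

The next lemma is part of the classification of reducible polytopes in \cite{Vin71,Mar}.

\begin{lemma}\label{lem-red}
Let $P$ be 2-perfect, and let $S_1$ be a component of $S$ of negative type. If $S_1\ne S$, then some point of $P$ lies on all the facets in $S_1$. In particular, if $P$ is perfect, then $S_1=S$.
\end{lemma}
\begin{proof}
Put $S_2=S\setminus S_1$, and let $x$ be a Perron vector of $S_1$. For $s\in S_1$ and small $\epsilon$, the vector $x+\epsilon v_s$ gives a point of $F_{S_2}$. If $S_2$ were not spherical, then $F_{S_2}$ would be a single point, so each $v_s$ would be a multiple of $x$. The multiple is negative, since $\alpha_s(x)<0<\alpha_s(v_s)$. Then $A_{st}>0$ for all $s,t\in S_1$, which is impossible as $|S_1|\ge2$.

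So $S_2$ is spherical. Choose $c>0$ with $A_{S_2}c>0$. Then $-\sum_{s\in S_2}c_sv_s$ gives a point of $F_{S_1}$. Its stabilizer is infinite.
\end{proof}

\section{Cyclic faces and the choice of a small face}\label{sec-setting}

\subsection{General setting}
Until the proof of Theorem \ref{thm-main} at the end of Section \ref{sec-collinear}, we assume the following and work toward a contradiction.

\begin{hypothesis}\label{hyp}
\leavevmode
\begin{itemize}
\item $P$ is 2-perfect and $n\ge10^{76}$.
\item $S$ is connected and is neither spherical nor affine.
\item $S_v$ is subaffine for every vertex $v$.
\end{itemize}
\end{hypothesis}

We record two consequences.
\begin{itemize}
\item[(H1)] The Perron vector of a connected set of zero type is nonzero. Indeed, such a set is affine, so it is not all of $S$, and some facet is joined to it.
\item[(H2)] If $S_v$ contains a connected set $Z$ of negative type, then $S_v=Z$. Indeed, $Z$ is affine, so it is a component of $S_v$ by (D2). Now apply Lemma \ref{lem-red} to the link of $v$.
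\end{itemize}

\begin{definition}\label{def-cyc}
A \emph{cyclic pair} $(Y,Z)$ consists of a set $Y\subset S$ with $n+1$ nodes and a component $Z$ of $Y$, such that $Z$ is a cycle and $Y\setminus Z$ is spherical. We call $\Delta=F_{Y\setminus Z}$ a \emph{cyclic simplex}, and $Z$ its cycle. A face is \emph{cyclic} if it lies in a cyclic simplex.
\end{definition}

\begin{example}\label{ex-cycle}
Take a Cartan matrix with diagram $\tilde A_m$, $m\ge 2$, for which the products of the entries around the cycle in the two directions are different. It is of negative type and defines a perfect $m$-simplex, whose Vinberg domain is again a simplex. This gives properly convex reflection orbifolds with affine groups in every dimension. A cyclic simplex is a copy of such a polytope occurring as a face of $P$. Faces of this kind are present in the examples of \cite{Ben4,CLM}.
\end{example}

\begin{lemma}\label{lem-cyc}
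Let $(Y,Z)$ be a cyclic pair. Then $\Delta$ is a simplex of dimension $|Z|-1<n$. Its vertices are the points $F_{Y-z}$, $z\in Z$, and they have spherical diagrams. Every node outside $Y$ is joined to $Z$.
\end{lemma}
\begin{proof}
Each $Y-z$ is spherical, so it defines a vertex $x_z$ that lies on no other facet. Evaluating at the $x_z$ shows that the $\alpha_z$, $z\in Z$, form a basis of the dual of the span of $\Delta$. Hence the $\alpha_y$, $y\in Y$, form a basis of $V^*$. The simplex on which the $\alpha_z$ are nonpositive contains $\Delta$ and has vertices $x_z\in\Delta$, so it equals $\Delta$. If $\Delta=P$, then $S=Z$ is affine, which is excluded.

Let $x$ be a Perron vector of $Z$. If $Z$ were of zero type, then all the $\alpha_y$ would vanish on $x$, contrary to (H1). So $x$ is a relative interior point of $\Delta$. The diagram of $\Delta$ is $Y\setminus Z$, and therefore $\alpha_r(x)<0$ for $r\notin Y$.
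\end{proof}

It follows that the diagram $X$ of a face of $\Delta$ satisfies $Y\setminus Z\subset X\subset Y$.

Let $v$ be a vertex with $S_v$ spherical. The edges at $v$ correspond to the nodes $z\in S_v$ by $z\mapsto F_{S_v-z}$. If $v$ is a vertex of $\Delta$, then the edges of $\Delta$ at $v$ correspond to the nodes of $Z\cap S_v$. This set is a component of $S_v$, and we call it a \emph{cyclic component}. It determines $\Delta$, since $Y$ is the union of the diagrams of the two endpoints of any edge of $\Delta$. For nonempty $J\subset S_v$, the face $F_{S_v\setminus J}$ is cyclic if and only if $J$ lies in one cyclic component.

\begin{definition}
Let $e$ be an edge. A node $i\in T_e$ is \emph{free for $e$} if $e$ lies in no cyclic simplex whose cycle contains $i$.
\end{definition}

Freeness depends only on the component of $T_e$ containing $i$, because $Z$ is a component of $Y$ and $Y\supset T_e$.

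\subsection{The main counting estimate}
Put $k=10^{36}$, so that $n\ge10^4k^2$. Counting faces by their extreme vertices for a generic affine function is classical. Khovanskii \cite{Kho} applied this method to polytopes that are simple along their edges.

\begin{proposition}[Small face]\label{prop-small}
There are an edge $e$ and a set $I\subset T_e$ with $|I|=k$ such that
\begin{itemize}
\item the nodes of $I$ are at mutual distance greater than $30$ in $T_e$;
\item at least half of them are free for $e$;
\item $F_{T_e\setminus I}$ has at most $400k$ non-cyclic facets.
\end{itemize}
\end{proposition}
\begin{proof}
Regard $P$ as a convex polytope in an affine chart. For each vertex $v$, choose a cross-section $L_v$ of the tangent cone at $v$. This is a simple $(n-1)$-polytope whose vertices correspond to the edges at $v$. Choose an affine function $h$ that separates the vertices of $P$, such that $h_v=h-h(v)$ separates the vertices of each $L_v$.

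For $j\ge2$, let $N_j$ be the number of non-cyclic $j$-faces. A \emph{marked $j$-face} is a non-cyclic $j$-face together with a vertex at which $h$ attains its maximum or minimum on that face. There are $2N_j$ of them. We sort them into \emph{bundles}. Each bundle $x$ has a set of nodes $D_x$, and its marked faces correspond to certain subsets of $D_x$, which we call \emph{admissible}.
\begin{itemize}
\item If $S_v$ is spherical, there are two bundles at $v$. For one, $D_x\subset S_v$ corresponds to the edges going up from $v$, and for the other, to those going down. The marked $j$-faces are the $F_{S_v\setminus J}$, where $J\subset D_x$ has $j$ elements and does not lie in a cyclic component.
\item Otherwise no face through $v$ is cyclic, and there is one bundle for each edge $e$ at $v$. The nodes $i\in T_e$ correspond to the neighbors $e_i$ of $e$ in $L_v$. Put $D_x=\{i\mid h_v(e_i)/h_v(e)>1\}$. The marked $j$-faces are the $F_{T_e\setminus J}$, where $J\subset D_x$ has $j-1$ elements.
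\end{itemize}
In the second case, a face is marked at $v$ exactly when $h_v$ has constant sign on the corresponding face of $L_v$. It belongs to the bundle of the vertex of that face at which $|h_v|$ is smallest.

Let $\nu_j(x)$ be the number of marked $j$-faces in $x$. Call $x$ \emph{large} if $|D_x|\ge n/12$, and \emph{small} otherwise.

(i) We first show that
\begin{equation}\label{eq-charge}
\sum_{x\ \mathrm{small}}\nu_k(x)\le12\sum_{x\ \mathrm{large}}\nu_k(x).
\end{equation}
Call a cyclic simplex \emph{big} if its dimension exceeds $n/2$. Distinct big simplices have no common vertex. We prove \eqref{eq-charge} separately for three kinds of vertices.

Suppose that $S_v$ is not spherical. A polygon in $L_v$ has at most two sides on which $h_v$ changes sign, and so at least one on which it does not. Every edge of $L_v$ lies in the same number of polygons. Hence $h_v$ has constant sign on at least a third of the edges of $L_v$. Each such edge is counted in exactly one $D_x$, so the mean of $|D_x|$ over the bundles at $v$ is at least $(n-1)/6$. As $|D_x|\le n-1$, at least $1/13$ of these bundles are large. Since $\nu_k(x)=\binom{|D_x|}{k-1}$, inequality \eqref{eq-charge} holds at $v$.

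Suppose that $S_v$ is spherical, that $v$ lies in no big simplex, and that one bundle $x$ at $v$ is small. The other bundle $x'$ has $|D_{x'}|>11n/12$. Two random distinct elements of $D_{x'}$ lie in a common cyclic component with probability at most $6/11$. Therefore
\[\nu_k(x')\ge\tfrac5{11}\tbinom{|D_{x'}|}{k}\ge\tfrac5{11}\nu_k(x).\]

Finally, we treat together the vertices of a big simplex $\Delta$ of dimension $m$. Each of them has $b=n-m$ edges outside $\Delta$. Put $m_0=\lceil n/12\rceil$. An admissible set contains one of these $b$ edges, so a small bundle has $\nu_k\le b\binom{m_0}{k-1}$. There is at most one small bundle at each vertex. Order the vertices of $\Delta$ by $h$. At least $m+1-2m_0\ge(m+1)/2$ of them have at least $m_0$ edges of $\Delta$ going up and at least $m_0$ going down. At such a vertex both bundles are large. Together they contain at least $b\binom{m_0}{k-1}$ marked faces, obtained by taking one outside edge and $k-1$ edges of $\Delta$ on the same side. This completes the proof of \eqref{eq-charge}.

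(ii) Let $x$ be large. Any subset of $D_x$ containing an admissible set is admissible. Double counting gives
\begin{equation}\label{eq-ratio}
(k+1)\nu_{k+1}(x)\ge(|D_x|-k)\,\nu_k(x)\ge\frac n{13}\,\nu_k(x).
\end{equation}
Call a marked $(k+1)$-face of $x$ \emph{spread} if the nodes of its set $J$ are at mutual distance greater than $30$ in $S_v$ (in the first case) or in $T_e$ (in the second). If $a,a'\in J$ are distinct and at distance at most $30$, then they lie in one component, so $J-a$ is still admissible. By (D1), at most $91k\,\nu_k(x)$ of the marked $(k+1)$-faces of $x$ are not spread. By \eqref{eq-ratio} and $n\ge10^4k^2$, this is at most $\nu_{k+1}(x)/2$.

Combining this with \eqref{eq-charge} and \eqref{eq-ratio}, the number of spread marked $(k+1)$-faces is at least
\[\frac12\cdot\frac{n}{13(k+1)}\cdot\frac{2N_k}{13}=\frac{nN_k}{169(k+1)}.\]
Here $N_k>0$, since no vertex diagram is a single cyclic component by Lemma \ref{lem-cyc}. A $k$-face is a facet of fewer than $n$ faces, and each of these is marked at most twice. So some spread marked $(k+1)$-face has at most $338(k+1)\le400k$ non-cyclic facets.

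(iii) If this face is marked at a vertex with non-spherical diagram, then take the edge $e$ of its bundle and $I=J$. All nodes are free for $e$.

Otherwise $J\subset S_v$ has $k+1$ elements. Choose $z\in J$ outside the cyclic components, if possible. If this is not possible, then $J$ meets at least two cyclic components, and we choose $z$ in one that contains at most half of $J$. Take $e=F_{S_v-z}$ and $I=J-z$. A node of $I$ that is not free lies in the cyclic component of $z$, so at most half of the nodes are not free. Distances do not decrease in passing from $S_v$ to $T_e$.
\end{proof}

\subsection{The plan of the proof of Theorem \ref{thm-main}}
Fix $e$ and $I$ as in Proposition \ref{prop-small}, and write $T=T_e$. Put
\[\Sigma=\{s\in S\setminus T\mid (T\setminus I)+s \hbox{ is spherical and } F_{(T\setminus I)+s}\hbox{ is not cyclic}\}.\]
Then $|\Sigma|\le400k$.

A node $i$ of a spherical diagram is \emph{deep} if every node within distance $10$ of $i$ has exactly two neighbors, joined to it with label $3$. The nodes within distance $10$ then form a path $\sigma_i$. A node outside the diagram is \emph{near} $i$ if it is joined to $\sigma_i$.

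Put $q=400$.

\begin{proposition}[Dichotomy]\label{prop-dich}
There is $I'\subset I$ with $|I'|=q$ satisfying one of the following.
\begin{description}
\item[Scattered case] The nodes $i\in I'$ lie in distinct components $C_i$ of $T$. If $s\notin T$ and $(T\setminus I')+s$ is spherical, then $s$ is joined to at most one of the $C_i$.
\item[Collinear case] The nodes of $I'$ are deep, are free for $e$, and lie in one component of $T$. If $s\in\Sigma$ and $(T\setminus I')+s$ is spherical, then $s$ is near at most one of them.
\end{description}
\end{proposition}
\begin{proof}
Let $I_0$ be the set of free nodes of $I$, and put $M=10^{12}$. We define a set $I_1\subset I_0$ and subsets $J(s)\subset I_1$ for $s\in\Sigma$, in one of two ways.
\begin{itemize}
\item[(a)] Suppose that at least $k/4$ nodes of $I_0$ lie in components of $T$ containing fewer than $M$ nodes of $I_0$. Let $I_1$ consist of one node of $I_0$ from each of these components, so that $|I_1|\ge k/(4M)$. Let $J(s)$ be the set of $i\in I_1$ whose component is joined to $s$.
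\item[(b)] Otherwise at least $k/4$ nodes of $I_0$ lie in components containing at least $M$ of them. By (D3) and the spacing of $I$, at most two of these nodes in each component fail to be deep. Let $I_1$ consist of the deep ones, so that $|I_1|\ge k/5$. Let $J(s)$ be the set of $i\in I_1$ such that $s$ is near $i$.
\end{itemize}
Suppose that $I'\subset I_1$ has $q$ elements and that $(T\setminus I')+s$ is spherical. In both cases, distinct elements of $J(s)\setminus I'$ give distinct neighbors of $s$ in $T\setminus I'$. Hence $|J(s)|\le q+3$.

Form a graph on $I_1$ by connecting all pairs in $J(s)$, for every $s\in\Sigma$ with $|J(s)|\le q+3$. It has at most $400k\binom{403}{2}<3.3\cdot10^7k$ edges. If $I'$ is an independent set of size $q$, then $|J(s)\cap I'|\le1$ for every $s\in\Sigma$ such that $(T\setminus I')+s$ is spherical. By Tur\'an's theorem, a graph with $\nu$ vertices and mean degree $\delta$ has an independent set of size at least $\nu/(\delta+1)$.

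In case (b), the nodes of $I_1$ in some component of $T$ span a subgraph of mean degree at most $3.3\cdot10^8$. There are at least $M-2$ of them, so they include an independent set of size $q$. This is the collinear case.

In case (a), there is an independent set of size at least
\[\frac{(k/4M)^2}{7\cdot10^7k}>q.\]
Choose $I'$ of size $q$ in it. It remains to show that $s\in\Sigma$ whenever $s\notin T$ and $(T\setminus I')+s$ is spherical. If not, then $F_{(T\setminus I)+s}$ lies in the simplex of a cyclic pair $(Y,Z)$, and so does its face $F_{(T\setminus I')+s}$. Thus
\[Y\setminus Z\subset(T\setminus I)+s\quad\hbox{and}\quad T\setminus I'\subset Y,\]
which gives $I\setminus I'\subset Z$. Only $q+2$ nodes of $Y$ lie outside $T\setminus I'$. So $Z\cap(T\setminus I')$ is a union of at most $q+2$ arcs, and it meets at most $q+2$ components of $T$. But $I_1\setminus I'$ meets more than $q+2$ components.
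\end{proof}

We exclude the scattered case in Section \ref{sec-scattered} and the collinear case in Section \ref{sec-collinear}. In each case we find many facets that are attached to $T$ at different places and have a common point. Their polar vectors, projected to the plane spanned by $e$, then give a contradiction.

\section{The general theory and the scattered case}\label{sec-scattered}

\subsection{The projection to an edge}
Let $E\subset V$ be the two-dimensional subspace spanned by $e$. Write $A_T^{-1}=(g_{ab})$. Then $g_{ab}>0$ when $a,b$ lie in one component of $T$, and $g_{ab}=0$ otherwise. For $t\notin T$, put
\[w_t=v_t+\sum_{a,b\in T}g_{ab}\,|A_{bt}|\,v_a .\]
Since $\alpha_c(w_t)=0$ for all $c\in T$, we have $w_t\in E$. For $s,t\notin T$, define
\begin{equation}\label{eq-K}
K_{st}=\alpha_s(w_t)=A_{st}-\sum_{a,b\in T}|A_{sa}|\,g_{ab}\,|A_{bt}|.
\end{equation}

\begin{lemma}[Rank two]\label{lem-K}
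\leavevmode
\begin{itemize}
\item[(i)] The matrix $K$ has rank at most two.
\item[(ii)] For $s\ne t$ we have $K_{st}\le0$, with equality exactly when $s$ and $t$ are not linked through $T$.
\item[(iii)] If $K_{ss}=0$, then $w_s$ represents an endpoint $p$ of $e$, and $p$ lies on $s$. Every facet not containing $p$ is linked to $s$ through $T$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (i) holds because $\dim E=2$, and (ii) is immediate from \eqref{eq-K}.

Suppose that $K_{ss}=0$. The vector $w_s$ is a positive combination of the $v_a$, with $a$ ranging over the component of $s$ in $T+s$. It is annihilated by $\alpha_a$ for all $a\in T+s$. So this component is of zero type and $w_s$ is its Perron vector, which is nonzero by (H1). Thus $w_s$ represents a point of $e$ lying on the facet $s\notin T$, and this point must be an endpoint. A facet $r$ not containing it lies outside $T+s$ and has $K_{rs}<0$.
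\end{proof}

\subsection{The proof for the scattered case}

\begin{proposition}\label{prop-scat}
The scattered case does not occur.
\end{proposition}
\begin{proof}
Let $F'=F_{T\setminus I'}$. Its facets are cut out by the nodes of $I'$ and of
\[\Sigma'=\{s\notin T\mid(T\setminus I')+s\hbox{ is spherical}\}.\]
Let $T^0$ be the union of the components of $T$ that do not meet $I'$.

For $i\in I'$, put $\omega_i=-\sum_{a}g_{ai}v_a$. Then $\alpha_j(\omega_i)=-\delta_{ij}$ for $j\in T$. For $s\notin T$, the number $\alpha_s(\omega_i)$ is positive if $s$ is joined to $C_i$, and is zero otherwise. The cone over $F'$ consists of the vectors $u+\sum_{i\in I'}y_i\omega_i$, with $u\in E$ and $y_i\ge0$, such that
\begin{equation}\label{eq-cone}
\alpha_s(u)+\sum_{i\in I'}y_i\,\alpha_s(\omega_i)\le0\quad\hbox{for all }s\in\Sigma'.
\end{equation}
By assumption, each of these inequalities involves at most one $y_i$. Also, each $y_i$ is involved in some inequality. Otherwise $\omega_i$ would represent a point of $P$, so no facet outside $T$ would be joined to $C_i$, and $S$ would be disconnected.

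Fix $u$ representing an interior point of $e$. For each $i$, let $f_i>0$ be the largest value of $y_i$ allowed by \eqref{eq-cone}, and let $s_i\in\Sigma'$ be a facet giving this bound. The $s_i$ are distinct, and $u+\sum_{i\in I'} f_i\omega_i$ is a point of $F'$ lying on all of them. Hence $T^0\cup\{s_i\mid i\in I'\}$ is subaffine.

Two of the $s_i$ are linked through $T$ only if they are linked through $T^0$. By Lemma \ref{lem-link}, at least $400/13>30$ of them are pairwise unlinked. The corresponding submatrix of $K$ is diagonal and has rank at most two. So at least $28$ of these facets have $K_{ss}=0$. By Lemma \ref{lem-K}(iii), there are an endpoint $p$ of $e$ and a set $I''\subset I'$ with $14$ elements such that $w_{s_i}$ represents $p$ for all $i\in I''$.

Consider the intersection of $F'$ with the facets $s_i$, $i\in I''$. This face contains $p$ and also the different point $u+\sum_{i\in I''}f_i\omega_i$. So it has a vertex $p'\ne p$. Some facet of $F'$ contains $p'$ but not $p$. Since every facet in $T$ contains $p$, this facet is cut out by some $r\in\Sigma'$.

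By Lemma \ref{lem-K}(iii), $r$ is linked through $T$ to all $14$ of the $s_i$, $i\in I''$. As $r$ is joined to at most one $C_i$, it is linked through $T^0$ to at least $13$ of them. But $r$, these $s_i$ and $T^0$ all lie in the subaffine diagram $S_{p'}$. This contradicts Lemma \ref{lem-link}.
\end{proof}

\section{The collinear case}\label{sec-collinear}

\subsection{The sides of a polygon}
In this subsection, $f$ is an arbitrary edge of $P$, with diagram $U$, and $i\in U$. The face $F_{U-i}$ is a polygon. Its edges other than $f$ have the form $F_{U-i+s}$ with $s\notin U$. We call these nodes $s$ the \emph{sides}.

\begin{lemma}[Near side]\label{lem-near}
If $i$ is deep and is free for $f$, then some side is near $i$.
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_l$, $l\ge2$, be the sides in their order around the polygon. Then $s_1$ and $s_l$ pass through the two endpoints of $f$. Suppose that no side is near $i$.

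(i) We claim that $Y_a=U+s_a+s_{a+1}$ is subaffine for $1\le a<l$. The diagram $Y_a-i$ is subaffine, since it is contained in the diagram of a vertex of the polygon. In $Y_a-i$, each of the two neighbors of $i$ is a plain end of a component with at least ten nodes. By (D3), there are two possibilities. If both neighbors lie in one component, then it is a path with two plain ends, and adding $i$ makes a cycle. If they lie in two components, then adding $i$ makes a path of the kind listed in (D3). The other components are unchanged. This proves the claim.

(ii) Let $Y=Y_1$. The facets in $U+s_1$ meet in a vertex that does not lie on $s_2$. So the $n+1$ forms $\alpha_y$, $y\in Y$, are independent. Hence $Y$ has no component of zero type, by (H1). Nor is $Y$ spherical, since Lemma \ref{lem-face} would then force $S=Y$. Thus $Y$ has a component of negative type.

Such a component must contain $i$. Otherwise it lies in the diagram of the vertex between $s_1$ and $s_2$. That diagram also contains the neighbors of $i$, which contradicts (H2). So the component $Z$ of $i$ is the only one of negative type. It is a cycle, and $(Y,Z)$ is a cyclic pair.

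(iii) Since $U$ is a forest, $Z$ contains $s_1$ or $s_2$. If it contained both, then $f$ would lie in the simplex of $(Y,Z)$, and $i$ would not be free. So $Z$ contains exactly one of them.

Suppose that $s_2\in Z$ and $l\ge3$. Then $s_3$ is joined to $Z$ by Lemma \ref{lem-cyc}. Since $Z+s_3\subset Y_2$, this contradicts (i) and (D2).

In the remaining cases, the side in $Z$ passes through an endpoint $p$ of $f$. Then $Z\subset S_p$, and $S_p=Z$ by (H2). Thus $Y=Z+s$, where $s$ is the other of the two sides. The simplex defined by $\alpha_y\le0$, $y\in Y$, has as its vertices $p$ and the points $F_{Y-z}$, $z\in Z$. These all lie in $P$, so $P$ is this simplex. Then $S=Y$ is disconnected, a contradiction.
\end{proof}

To apply this lemma repeatedly, we need the new edge to retain the freeness.

\begin{lemma}[Free side]\label{lem-free}
Let $i$ be deep and free for $f$, and let $i^+$ be one of its two neighbors in $U$. Then there is a side $s$ near $i$ such that $i^+$ is free for the edge $F_{U-i+s}$.
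\end{lemma}
\begin{proof}
Take a side $s$ near $i$, and suppose that $i^+$ is not free for $F_{U-i+s}$. Then there is a cyclic pair $(Y,Z)$ with
\[Y=U-i+s+a+b\quad\hbox{and}\quad a,b,i^+\in Z.\]
If $s\in Z$, then $Y\setminus Z\subset U-i$, so the whole polygon lies in the cyclic simplex. Then $i\in Y$, and $i\in Z$ because $i$ is joined to $i^+$. This contradicts the freeness of $i$. So $s\notin Z$, and $s$ is not joined to $Z$.

If $i\in\{a,b\}$, then the path $\sigma_i$ lies in $Y$, and hence in $Z$. This is impossible, since $s$ is near $i$. So $a,b\notin U$.

The node $i^+$ has two neighbors in $Z$ but only one in $U-i$. We may therefore assume that $a$ is joined to $i^+$. Since $U-i+a\subset Y-b$ is spherical, $a$ is a side, and it is near $i$.

We claim that $i^+$ is free for $f'=F_{U-i+a}$. The vertex $F_{Y-b}$ is an endpoint of $f'$, and at this vertex $f'$ corresponds to the node $s$. If $i^+$ were not free for $f'$, then $s$ and $i^+$ would lie in one cyclic component of $Y-b$. But the component of $i^+$ in $Y-b$ is $Z-b$, which does not contain $s$.
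\end{proof}

\subsection{A walk along edges}
Assume that we are in the collinear case. Let $\cC$ be the component of $T$ containing $I'$. List the nodes of $I'$ as $i_1,\dots,i_q$ in their order along $\cC$.

\begin{lemma}[Walk]\label{lem-walk}
There are $s_1,\dots,s_{q-1}\notin T$ such that
\begin{itemize}
\item $s_j$ is near $i_j$ and is near no other node of $I'$;
\item $(T\setminus\{i_1,\dots,i_{q-1}\})\cup\{s_1,\dots,s_{q-1}\}$ is spherical.
\end{itemize}
\end{lemma}
\begin{proof}
We choose the $s_j$ inductively so that they satisfy the first condition, and so that
\[T_j=(T\setminus\{i_1,\dots,i_j\})\cup\{s_1,\dots,s_j\}\]
is the diagram of an edge $e_j$ for which $i_q$ is free. We start with $e_0=e$.

Suppose that $e_{j-1}$ has been found, with $j\le q-1$. The node $i_j$ lies in the same component of $T_{j-1}$ as $i_q$, so it is free for $e_{j-1}$. It is deep in $T_{j-1}$, with the same path $\sigma_{i_j}$, because none of $s_1,\dots,s_{j-1}$ is near it. Apply Lemma \ref{lem-free}, taking for $i_j^+$ the neighbor of $i_j$ in the direction of $i_q$. We obtain a side $s_j$ near $i_j$ and an edge $e_j$ for which $i_j^+$, and hence $i_q$, is free. The nodes $i_1,\dots,i_{j-1}$ are not joined to $\sigma_{i_j}$, so $s_j\notin T$.

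The set $(T\setminus I')+s_j$ lies in $T_j$, so it is spherical. Suppose that $F_{(T\setminus I)+s_j}$ lay in the simplex of a cyclic pair $(Y,Z)$. Then so would $e_j$, giving $i_q\in T_j\subset Y$. Since $Y\setminus Z\subset(T\setminus I)+s_j$, we would have $i_q\in Z$, contrary to freeness. Hence $s_j\in\Sigma$. By Proposition \ref{prop-dich}, $s_j$ is near no other node of $I'$.
\end{proof}

\subsection{The proof for the collinear case}

\begin{proposition}\label{prop-coll}
The collinear case does not occur.
\end{proposition}
\begin{proof}
Let $s_1,\dots,s_{q-1}$ be as in Lemma \ref{lem-walk}. The diagram $\cC\setminus I'$ consists of two end pieces and the paths between consecutive nodes of $I'$. By (D1), $s_j$ cannot be joined to a node of one of these paths outside $\bigcup_m\sigma_{i_m}$, since that node would have degree three and two long branches. By (D2), at most eight of the $s_j$ are joined to an end piece. For each of the others, all neighbors of $s_j$ in $\cC$ lie in $\sigma_{i_j}$.

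By Lemma \ref{lem-link}, we can choose $11$ of these remaining facets that are pairwise not linked through $T\setminus\cC$. For a chosen $s=s_j$, write $\sigma(s)=\sigma_{i_j}$.

Replacing $(\alpha_a,v_a)$ by $(\lambda_a\alpha_a,\lambda_a^{-1}v_a)$ with $\lambda_a>0$ changes neither $P$ nor its reflections. Since $T$ is a forest, we may thus assume that $A_T$ is symmetric. Identify the path $\Pi\subset\cC$ running from $\sigma_{i_1}$ through $\sigma_{i_q}$ with an interval of integers. For a chosen $t$, put
\[\phi_t(a)=\sum_{b\in\cC}g_{ab}\,|A_{bt}|\quad\hbox{for } a\in\cC.\]
By (D3), every node of $\Pi$ has exactly two neighbors, joined to it with label $3$. Hence
\[2\phi_t(a)-\phi_t(a-1)-\phi_t(a+1)=|A_{at}|\quad\hbox{for }a\in\Pi.\]
Extend $\phi_t$ piecewise linearly to the real interval spanned by $\Pi$. It is affine on each side of $\sigma(t)$, and its slope drops by $\sum_{a\in\Pi}|A_{at}|>0$ across $\sigma(t)$.

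For a chosen $s$, put $m_s=\sum_{a\in\sigma(s)}|A_{sa}|>0$. Let $a_s$ be the barycenter of $\sigma(s)$ for the weights $|A_{sa}|$. If $s\ne t$ are both chosen, then $A_{st}=0$, and only $\cC$ contributes to the sum in \eqref{eq-K}. As $\phi_t$ is affine on $\sigma(s)$, we get
\[K_{st}=-m_s\,\phi_t(a_s).\]

Order the $11$ facets along $\Pi$, and let $t_1,t_2,t_3$ be the third, sixth and ninth. By Lemma \ref{lem-K}(i), there is $(c_1,c_2,c_3)\ne0$ with $\sum_rc_rK_{st_r}=0$ for all $s$. So $\phi=\sum_rc_r\phi_{t_r}$ vanishes at $a_s$ for each of the other eight chosen facets $s$. The paths $\sigma(t_r)$ leave four complementary intervals. On each of them, $\phi$ is affine and has two distinct zeros. Its slope is therefore zero on all four. Comparing the slopes on the two sides of $\sigma(t_r)$ gives $c_r=0$ for each $r$, a contradiction.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm-main}]
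By Propositions \ref{prop-dich}, \ref{prop-scat} and \ref{prop-coll}, no Coxeter polytope satisfies Hypothesis \ref{hyp}.

First consider a perfect polytope of dimension at least $10^{76}$. A component of its diagram that is neither spherical nor affine would be of negative type. By Lemma \ref{lem-red}, it would be the whole diagram, and Hypothesis \ref{hyp} would hold. So the diagram is subaffine.

Now let $P$ be 2-perfect with $n>10^{76}$. Its links are perfect and have dimension at least $10^{76}$, so $S_v$ is subaffine for every vertex $v$. Suppose that a component $S_1$ of $S$ is neither spherical nor affine. If $S_1=S$, then Hypothesis \ref{hyp} holds, which is impossible. If $S_1\ne S$, then $S_1$ is contained in some $S_v$ by Lemma \ref{lem-red}, which is impossible as well. Hence $S$ is subaffine.
\end{proof}

\section{Closed and finite-volume reflection orbifolds}\label{sec-cor}

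\subsection{Two known results}
We use the following.
\begin{itemize}
\item Suppose that a Coxeter group acts faithfully, properly and cocompactly on a properly convex domain by projective transformations. Then its standard generators act as projective reflections. This comes from work of Davis and of Charney and Davis; see \cite[Theorem 4.15]{LM}.
\item Suppose that $S$ is connected and of negative type. Then $P$ has finite Hilbert volume in its Vinberg domain if and only if $P$ is \emph{quasi-perfect}, that is, the link of every vertex is a spherical or a compact Euclidean Coxeter polytope. This is the theorem of Fl\'echelles and Hwang \cite{FH}. A quasi-perfect polytope is 2-perfect.
\end{itemize}

\subsection{The proof of Corollary \ref{cor-main}}
(i) By the first result, we may assume that $\Gamma$ is generated by reflections. Since $\Gamma$ acts properly, the mirrors of its reflections are locally finite in the domain. The closure $P$ of a component of their complement is a fundamental domain, and the reflections in its walls generate $\Gamma$. By cocompactness, $P$ is a polytope contained in the domain. It is a Coxeter polytope with group $\Gamma$; see \cite{Vin71} and \cite[Section 4]{LM}. Its points have finite stabilizers, so it is perfect. Theorem \ref{thm-main} shows that $\Gamma$ is virtually abelian.

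(ii) The diagram $S$ is connected and of negative type. If the volume were finite, then $P$ would be 2-perfect by the second result. This contradicts Theorem \ref{thm-main}. \qed

\end{document}
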